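\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Pri}{\mathbf{\Delta}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On the Grothendieck--Serre conjecture for $SL_{1,D}$ over ramified regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be any regular semi-local domain, possibly ramified, with fraction field $K$, and let $D$ be an Azumaya $R$-algebra. We show that a unit of $R$ which is a reduced norm over $K$ is a reduced norm over $R$, provided the index of $D$ is not divisible by the square of a residue characteristic. This covers all algebras of square-free index and all algebras whose index is invertible in $R$.

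For an arbitrary index we bound the exponent of the obstruction, and we prove that the obstruction vanishes if $R$ is excellent of dimension at most $5$. We also show that projective resolution of singularities over $\Z$ implies its vanishing for all $R$ and $D$.
\end{abstract}

\section{Introduction}
The Grothendieck--Serre conjecture predicts that a torsor under a reductive group scheme over a regular local ring $R$ is trivial once it is trivial over the fraction field $K$. For the norm one group $SL_{1,D}$ of an Azumaya $R$-algebra $D$ this is the equality
\begin{equation}\label{GS}
R^\times\cap \Nrd(D_K^\times)=\Nrd(D^\times).
\end{equation}
I.~Panin \cite{P1} proved \eqref{GS} for unramified rings of mixed characteristic, and more generally for rings geometrically regular over a discrete valuation ring. Here we allow all regular rings, for instance $\Z[x_1,\dots,x_d]_{(p,x_1,\dots,x_d)}/(p-f)$ with an arbitrary $f\in(x_1,\dots,x_d)^2$. For a local ring of residue characteristic $p$ we prove \eqref{GS} whenever $p^2$ does not divide the index of $D_K$.

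The proof treats one prime at a time. At a prime invertible in $R$ we keep the $K$-theoretic reduction of \cite{PS} and \cite{P1}. The geometric presentation lemma is not available, so we move cycles on the Severi--Brauer scheme of $D$, using Gabber's alterations. At a residue characteristic these alterations give no information. There we prove a purity statement for syntomic cohomology and deduce that the class $(a)\cup[D]$ vanishes over $R$ if it vanishes over $K$. By rigidity it then vanishes over a smooth $\Z$-algebra mapping to $R$, where the Merkurjev--Suslin theorem and the unramified case apply.

The closest earlier results are the following.

\smallskip $\bullet$ For rings containing a field, \eqref{GS} goes back to Panin and Suslin \cite{PS}. For such rings the whole conjecture is proved in \cite{FP} and \cite{P2}.

\smallskip $\bullet$ For unramified rings, \v{C}esnavi\v{c}ius and Fedorov \cite{CF} settled totally isotropic groups, and Liu \cite{Liu} recently settled all reductive groups.

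\smallskip $\bullet$ For arbitrary regular local rings of dimension two, \eqref{GS} is due to Ojanguren \cite{Oj}. Quasi-split groups over these rings are treated by Guo \cite{Gu}.

\smallskip $\bullet$ Tursunbaev \cite{T} has just proved that a rationally isotropic quadratic space over any regular semi-local domain containing $1/2$ is isotropic. This gives \eqref{GS} for quaternion algebras when $2\in R^\times$. The blow-up construction of our Section \ref{sec:moving} is the one used in \cite[Lemma 2.1]{T}, which develops a construction of Panin and Pimenov \cite{PP}. Our Lemma \ref{limit} adapts \cite[Lemma 5.3]{T}.

\smallskip $\bullet$ Assuming resolution of singularities, Chen and Ding \cite{CD} prove that the Chow groups of positive codimension vanish for a large class of regular local rings. Proposition \ref{chow} is an analogue with coefficients in $D$.

\smallskip $\bullet$ Bhatt and Mathew \cite{BM} describe the syntomic complexes of regular schemes. Our Lemma \ref{support} runs their method with supports. The passage from $H^3$ to the Gersten complex of $K_2$ is classical, see \cite{CSS}. For ramified rings the first two terms of that complex are studied by Li \cite{Li}, who also combines a torsion bound with divisibility.

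\section{Agreements}\label{agreements}
Throughout, $R$ is a regular semi-local domain, $K$ is its fraction field, and $U=\Spec R$;\\
$U^{(c)}$ is the set of points of codimension $c$;\\
$R$ is called \emph{geometric} if it is essentially of finite type over $\Z$;\\
$D$ is an Azumaya $R$-algebra of degree $m$, and $D_x=D\otimes_Rk(x)$;\\
the \emph{index} of $D$ is the index of $D_K$;\\
$G_{(\ell)}=G\otimes\Z_{(\ell)}$ for an abelian group $G$ and a prime $\ell$;\\
a Noetherian scheme is \emph{lci} if its local rings are complete intersections;\\
an \emph{alteration} is a projective, surjective, generically finite morphism of integral schemes.

Put
$$N(R,D)=\ker\bigl[R^\times/\Nrd(D^\times)\to K^\times/\Nrd(D_K^\times)\bigr].$$
Equality \eqref{GS} says that $N(R,D)=0$. This group is killed by $m$, so it is the direct sum of the groups $N(R,D)_{(\ell)}$ with $\ell\mid m$.

The ring $D$ is semi-local, so $D^\times\to K_1(D)$ is onto. Hence $N(R,D)$ depends only on the Brauer class of $D$. This class contains an algebra whose degree equals the index. Indeed, $D$ has finite global dimension, so $K_0(D)\to K_0(D_K)$ is onto. By \cite{DeM} every finitely generated projective $D$-module is a sum of copies of one indecomposable module $Q$. Thus $Q_K$ is simple, and $\mathrm{End}_D(Q)^{op}$ is the required algebra.

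Azumaya algebra structures on a free module of rank $m^2$ are parametrized by the smooth affine $\Z$-scheme $GL_{m^2}/PGL_m$. A choice of an $R$-basis of $D$ gives an $R$-point of it.

\section{Main results}
\begin{thm}\label{thm1}
Let $R$ be a regular semi-local domain and $D$ an Azumaya $R$-algebra of index $n$. Assume that $p^2\nmid n$ for every prime $p\notin R^\times$. Then every $a\in R^\times$ which is a reduced norm from $D_K$ is a reduced norm from $D$.
\end{thm}

This is the case $e=1$ of the next theorem.

\begin{thm}\label{thm2}
Let $R$ be a regular semi-local domain and $D$ an Azumaya $R$-algebra of any index $n$. Put
$$e=\prod_{p\mid n,\ p\notin R^\times}p^{\,v_p(n)-1}.$$
If $a\in R^\times$ is a reduced norm from $D_K$, then $a^e$ is a reduced norm from $D$.
\end{thm}

Consider the following weak form of resolution of singularities.

\medskip\noindent
{\bf (L)} \emph{For every prime $\ell$, every integral quasi-projective $\Z$-scheme has an alteration of degree prime to $\ell$ whose source is lci.}

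\begin{thm}\label{thm3}
Let $R$ be a regular semi-local domain. Equality \eqref{GS} holds for every Azumaya $R$-algebra $D$ in each of the following cases:

{\rm (a)} $R$ is excellent and $\dim R\le5$;

{\rm (b)} $R$ is arbitrary and statement {\rm (L)} is true.
\end{thm}

\begin{cor}\label{quat}
Let $R$ be a regular semi-local domain, and let $a,b,c\in R$ be such that $1+4a$, $b$, $c$ are units. If the equation
$$T_1^2+T_1T_2-aT_2^2-b\,(T_3^2+T_3T_4-aT_4^2)=c$$
is solvable in $K$, then it is solvable in $R$.
\end{cor}

The left hand side is the reduced norm of the quaternion algebra built from $b$ and the \'etale algebra $R[u]/(u^2-u-a)$, so Theorem \ref{thm1} applies. The corollary is new for ramified rings of residue characteristic $2$.

\begin{rem}
We do not prove \eqref{GS} unconditionally for all $R$ and $D$. What remains is the case where $R$ is ramified at a prime $p$ with $p^2\mid n$ and Theorem \ref{thm3}(a) does not apply. Projective resolution of singularities implies (L), and so it settles this case too. According to \cite{CD}, such a resolution theorem was announced in December 2026. We have not checked that announcement. Statement (L) is used only for Theorem \ref{thm3}(b).
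\end{rem}

\section{A moving proposition}\label{sec:moving}
For a point $y$ of a $U$-scheme of finite type, lying over $x\in U$, put
$$\delta(y)=\mathrm{trdeg}_{k(x)}k(y)-\dim\cO_{U,x}.$$
This is a dimension function. We grade Chow groups by $\delta$ and use the formalism of \cite[Chapter ``Chow Homology and Chern Classes'']{St}. In particular, a point of $U^{(c)}$ has $\delta=-c$.

\begin{prop}\label{moving}
Let $P$ be a smooth projective $U$-scheme of constant relative dimension. Let $Y$ be an lci scheme, projective over $U$, of pure $\delta$-dimension $-c<0$. Then $f_*[Y]=0$ in $\CH_{-c}(P)$ for every $U$-morphism $f:Y\to P$.
\end{prop}

\begin{proof}
It suffices to prove this in $\CH_{-c}(P)_{(\ell)}$ for each prime $\ell$. For a projective $U$-scheme $Z$ let $h(Z)$ be the largest dimension of a closed fibre of $Z\to U$, with $\dim\emptyset=-1$. By properness, $h(Z)=-1$ only if $Z$ is empty.

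We use the following cutting operation. Let $Z$ be non-empty, lci and of pure $\delta$-dimension, and let $\mathcal A$ be an ample line bundle on it. Choose a closed point on each irreducible component of $Z$ and of its closed fibres. By Serre vanishing, for a large $k$ prime to $\ell$ there is a section of $\mathcal A^{k}$ vanishing at none of these points. Since $Z$ is Cohen--Macaulay, the zero scheme $Z'$ is an effective Cartier divisor. So $Z'$ is lci of pure $\delta$-dimension one less, and
$$[Z']=k\,c_1(\mathcal A)\cap[Z],\qquad h(Z')\le h(Z)-1.$$

We argue by induction on $h(Y)$, and may assume $h(Y)\ge0$. Using $f$ and a projective embedding, embed $Y$ in $M=P\times\mathbb P^N$ with $N\geq 1$. Let $d$ be the relative dimension of $M$ and put $r=d+c>d$. As $M$ is regular and $Y$ is lci, the embedding is regular of codimension $r$.

Let $\rho:B\to M$ be the blow-up of $Y$. Its exceptional divisor $E$ is a $\mathbb P^{r-1}$-bundle over $Y$. If $u_1,\dots,u_r$ are local equations of $Y$, the charts of $B$ are cut out, locally in $M\times\mathbb A^{r-1}$, by the $r-1$ equations $u_j=u_iz_j$, $j\ne i$. Hence $B$ is lci of pure $\delta$-dimension $d$. Moreover
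$$h(B)\le\max(d,\ h(Y)+r-1)=h(Y)+r-1.$$
Take an ample $\mathcal H$ on $M$ such that $\mathcal A=\rho^*\mathcal H\otimes\cO(-E)$ is ample. Cutting $B$ successively $r$ times, we get an lci subscheme $Y'\subset B$, possibly empty, of pure $\delta$-dimension $-c$. It satisfies $h(Y')<h(Y)$ and $[Y']=k\,c_1(\mathcal A)^r\cap[B]$ with $k$ prime to $\ell$.

Put $\xi=c_1(\cO(-E))$. For $0<i<r$ the class $\rho_*(\xi^i\cap[B])$ comes from $\CH_{d-i}(Y)$, which is zero. Since $\cO(-E)|_E=\cO_E(1)$, the projective bundle formula gives $\rho_*(\xi^r\cap[B])=-[Y]$. By the projection formula,
$$\rho_*[Y']=k\,\bigl(c_1(\mathcal H)^r\cap[M]-[Y]\bigr).$$
Cutting $M$ itself $r>d=h(M)$ times gives the empty scheme. Thus $c_1(\mathcal H)^r\cap[M]=0$ in $\CH_{-c}(M)_{(\ell)}$. The image of $[Y']$ in $\CH_{-c}(P)_{(\ell)}$ is zero by induction. Hence so is the image of $[Y]$.
\end{proof}

\section{The geometric case and proof of Theorem \ref{thm3}}
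\begin{thm}\label{geom}
Let $\ell$ be a prime. One has $N(R,D)_{(\ell)}=0$ in each of the following cases:

{\rm (i)} $R$ is geometric and $\ell\in R^\times$;

{\rm (ii)} $R$ is geometric and {\rm (L)} is true;

{\rm (iii)} $R$ is excellent and $\dim R\le5$.
\end{thm}

Let $\cM^c$ be the category of finitely generated left $D$-modules with support of codimension at least $c$. Localization and d\'evissage \cite{Q} give exact sequences
\begin{multline}\label{loc}
K_1(\cM^c)\to\bigoplus_{x\in U^{(c)}}K_1(D_x)\to K_0(\cM^{c+1})\\
\to K_0(\cM^c)\to\bigoplus_{x\in U^{(c)}}K_0(D_x)\to0.
\end{multline}
Define $\CH^c(U,D)$ as the cokernel of the resulting map
$$\partial:\bigoplus_{x\in U^{(c-1)}}K_1(D_x)\to\bigoplus_{x\in U^{(c)}}K_0(D_x).$$
Identify $K_0(D_x)$ with $\ind(D_x)\Z$ by $[V]\mapsto\dim_{k(x)}(V)/m$. Then
\begin{equation}\label{bdry}
\partial=\dv\circ\Nrd.
\end{equation}
Indeed, the forgetful functor to $R$-modules commutes with $\partial$. It induces $\Nrd^m$ on $K_1(D_x)$ and multiplication by $m$ on $K_0(D_x)$. For $R$-modules $\partial$ is the divisor map, and the group of cycles is torsion free.

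\begin{prop}\label{chow}
In each of the cases of Theorem \ref{geom}, $\CH^c(U,D)_{(\ell)}=0$ for all $c\ge2$.
\end{prop}

\begin{proof}[Reducing Theorem \ref{geom} to Proposition \ref{chow}]
Localize all groups at $\ell$, and let $c\ge2$. By the proposition and \eqref{loc}, each element of $K_0(\cM^c)$ is the sum of an element which dies in $K_0(\cM^{c-1})$ and an element coming from $K_0(\cM^{c+1})$. Descending induction on $c$ shows that $K_0(\cM^2)\to K_0(\cM^1)$ is zero. Also $K_1(\cM^0)=K_1(D)$, because $D$ has finite global dimension. So the sequence
$$K_1(D)_{(\ell)}\to K_1(D_K)_{(\ell)}\xrightarrow{\partial}\bigoplus_{y\in U^{(1)}}K_0(D_y)_{(\ell)}$$
is exact. If $a=\Nrd(\alpha)$ is a unit of $R$, then $\partial\alpha=0$ by \eqref{bdry}. Hence $\alpha^k$ comes from $K_1(D)$ for some $k$ prime to $\ell$, and $a^k\in\Nrd(D^\times)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chow}]
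Let $\pi:P\to U$ be the Severi--Brauer scheme of $D$. Let $w\in P$ lie over $x$, with $k(w)/k(x)$ finite. The field $k(w)$ splits $D_x$. So $\ind(D_x)$ divides $[k(w):k(x)]$, and every norm from $k(w)^\times$ is a reduced norm from $D_x$. The proper push-forward of a principal cycle is either zero or the divisor of the norm. By \eqref{bdry}, push-forward of cycles therefore defines a homomorphism
$$\pi_*:\CH_{-c}(P)\to\CH^c(U,D).$$

Let $x\in U^{(c)}$. Choose a closed point $w$ of the fibre $P_x$ of degree $\ind(D_x)$, and let $W\subset P$ be its closure. The classes $\pi_*[W]$ generate $\CH^c(U,D)$. Suppose that $W$ has an alteration $Y\to W$ of degree $k$ prime to $\ell$ with $Y$ lci. Then $k[W]=0$ in $\CH_{-c}(P)$ by Proposition \ref{moving}. It remains to find $Y$.

In cases (i) and (ii), $R$ is a localization of a finitely generated ring $R_0$, and $W=W_0\otimes_{R_0}R$ for an integral projective $R_0$-scheme $W_0$. It is enough to alter $W_0$. In case (ii) use (L). In case (i) we may assume $\ell\in R_0^\times$. Then $W_0$ is either flat over $\Z[1/\ell]$ or of finite type over a prime field of characteristic different from $\ell$. Gabber's theorem \cite[Theorems 2.4 and 2.1]{IT} gives an alteration of degree prime to $\ell$ with regular source.

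In case (iii) the scheme $W$ is projective over an excellent ring, and $\dim W\le5-c\le3$. Such a scheme has a projective resolution of singularities by the theorem of Cossart and Piltant \cite{CP}; for projectivity see \cite[Proposition 2.14]{BMP}.
\end{proof}

To pass to arbitrary rings we use Popescu's theorem \cite[Theorems 1.3 and 3.8]{Po}: every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\Z$.

\begin{lem}\label{limit}
Let $\Lambda$ be $\Z$ or $\Z[1/\ell]$. Suppose that $N(\cO,D')_{(\ell)}=0$ for all geometric $\Lambda$-algebras $\cO$ and all Azumaya $\cO$-algebras $D'$. Then $N(R,D)_{(\ell)}=0$ for every regular semi-local domain $R$ over $\Lambda$ and every $D$.
\end{lem}

\begin{proof}
Let $a\in R^\times$ be a reduced norm from $D_K$. We use induction on the number of maximal ideals $\fm_1,\dots,\fm_s$ of $R$. If $s=1$, write $\Nrd(\alpha)=at^m$ with $\alpha\in D$ and $0\ne t\in R$. By Popescu's theorem the algebra $D$, the unit $a$ and this relation descend to a geometric local $\Lambda$-algebra. The claim follows.

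Let $s\ge2$. Apply the induction hypothesis to the semi-localization at $\fm_1,\dots,\fm_{s-1}$. After replacing $a$ by a power prime to $\ell$, we get
$$\Nrd(\alpha)=at^m,\qquad\alpha\in D,\quad t\in R\setminus(\fm_1\cup\dots\cup\fm_{s-1}).$$
If $t\notin\fm_s$ we are done. Otherwise $R/t^{m+1}R=R_{\fm_s}/t^{m+1}R_{\fm_s}$.

Let $B$ be the smooth $\Lambda$-algebra which parametrizes an Azumaya algebra structure on a free module of rank $m^2$, an element $\alpha$ of that algebra, and a scalar $t$. Our data give a map $B\to R$. By Popescu's theorem, $B\to R_{\fm_s}$ factors through a local homomorphism $C\to R_{\fm_s}$, where $C$ is a geometric local ring and $\Nrd(\alpha)\in t^mC$. Write
$$C=B[X]_{\mathfrak n}/(h_1,\dots,h_k).$$
Here $X$ is a finite set of variables, $\mathfrak n$ is a prime ideal, and the $h_j\in B[X]$ form part of a regular system of parameters at $\mathfrak n$.

Extend $B\to R$ to a map $\psi:B[X]\to R$ which agrees modulo $t^{m+1}$ with $B[X]\to R_{\fm_s}$. Then $\psi^{-1}(\fm_s)=\mathfrak n$ and $\psi(h_j)\in t^{m+1}R$. So $\psi$ extends to
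$$B'=B[X,Z_1,\dots,Z_k]/(h_j-t^{m+1}Z_j)_{j}\longrightarrow R.$$
Let $\mathfrak q_i\subset B'$ be the preimage of $\fm_i$, and let $\cO$ be the semi-localization of $B'$ at these primes.

For $i<s$ the ring $B'_{\mathfrak q_i}$ is regular, because $B'[1/t]=B[X][1/t]$. At the prime of $B[X,Z]$ given by $\mathfrak q_s$, the $h_j$ are still part of a regular system of parameters, and $t^{m+1}Z_j$ lies in the square of the maximal ideal. So $B'_{\mathfrak q_s}$ is regular too. All maximal ideals of $\cO$ contain the prime ideal $\ker(\cO\to R)$. Hence $\cO$ is connected, and it is a geometric ring.

We have $\Nrd(\alpha)\in t^m\cO$. This is clear at $\mathfrak q_i$ for $i<s$. It holds at $\mathfrak q_s$ because $B'_{\mathfrak q_s}/(t^m)$ is an algebra over $C/(t^m)$. The element $\tilde a=\Nrd(\alpha)/t^m$ of $\cO$ maps to $a$, so it is a unit. It is the reduced norm of $\alpha/t$ over the fraction field of $\cO$. By hypothesis, a power of $\tilde a$ prime to $\ell$ is a reduced norm over $\cO$. The same power of $a$ is a reduced norm over $R$.
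\end{proof}

Theorem \ref{geom}(i) and Lemma \ref{limit} with $\Lambda=\Z[1/\ell]$ give the following.

\begin{cor}\label{tame}
For every regular semi-local domain $R$, every $D$ and every prime $\ell\in R^\times$ one has $N(R,D)_{(\ell)}=0$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm3}]
Part (a) is Theorem \ref{geom}(iii) for all $\ell$. Part (b) follows from Theorem \ref{geom}(ii) and Lemma \ref{limit} with $\Lambda=\Z$.
\end{proof}

\section{Purity for syntomic cohomology}\label{sec:syn}
Fix a prime $p$. Let $\Z/p^\nu(i)$ be the syntomic complexes of Bhatt and Lurie \cite[\S8.4]{BL}, and write $H^q(-,\Z/p^\nu(i))$ for their cohomology. Multiplication by $p^s$ on $\Z_p(i)$ induces a map $\iota_s:\Z/p^\nu(i)\to\Z/p^{\nu+s}(i)$.

\begin{thm}\label{inj}
Let $R$ be a regular semi-local domain of characteristic zero. If $\gamma\in H^3(R,\Z/p^\nu(2))$ vanishes over $K$, then $\iota_s(\gamma)=0$ for some $s$.
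\end{thm}

We first list the facts that we use. Let $j$ denote the inclusion of the locus where $p$ is invertible. Let $\Pri\{i\}$ be twisted absolute prismatic cohomology and $\overline{\Pri}\{i\}$ its Hodge--Tate reduction. Let $\cN^{\ge k}$ be the Nygaard filtration and $\cN^k$ its graded pieces, which do not depend on the twist.

\medskip\noindent{\bf (S1)} \cite[\S8.4]{BL}. The complexes $\Z/p^\nu(i)$ satisfy \'etale descent, commute with filtered colimits of rings, and carry products. Where $p$ is invertible they are the sheaves $\mu_{p^\nu}^{\otimes i}$. The complex $\Z/p^\nu(1)$ is the fibre of $p^\nu$ on $R\Gamma_\et(-,\mathbb G_m)$. For each ring $A$ there is a fibre sequence
$$R\Gamma_\et(A,j_!\mu_{p^\nu}^{\otimes i})\to\Z/p^\nu(i)(A)\to
\mathrm{fib}\bigl(\cN^{\ge i}\Pri_A\{i\}\xrightarrow{\can-\varphi_i}\Pri_A\{i\}\bigr)/p^\nu.$$

\noindent{\bf (S2)} Let $(A,J)$ be a henselian pair with $A$ and $A/J$ free of $p$-torsion. Then $H^{i+1}(A,\Z/p^\nu(i))\to H^{i+1}(A/J,\Z/p^\nu(i))$ is injective. Indeed, the left term of the above sequence is the same for $A$ and $A/J$ by \cite{Ga}. The map on the right terms has fibre in degrees $\le i$ by \cite[Theorem 5.2]{AMMN}.

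\medskip\noindent{\bf (S3)} \cite[Theorem 1.8]{BM}. On a regular scheme flat over $\Z$, the \'etale cohomology sheaves of $\Z/p^\nu(i)$ vanish in degrees $>i$. The map $\Z/p^\nu(i)\to Rj_*\mu_{p^\nu}^{\otimes i}$ is bijective on cohomology sheaves in degrees $<i$. In degree $i$ it is injective, with image generated by the symbols of units.

\medskip\noindent{\bf (S4)} \cite[\S\S2 and 5]{BM}, \cite[Theorem 8.5.1]{BL}. There is a class $v_1\in H^0(\Z,\Z/p(p-1))$ such that, for every ring $A$, the colimit of the complexes $\Z/p(i+k(p-1))(A)$ along $v_1$ is $R\Gamma_\et(A[1/p],\mu_p^{\otimes i})$. Over a $p$-torsion free quasiregular semiperfectoid ring with prism $(\Pri,I)$, the class $v_1$ generates $I\Pri\{p-1\}/p$ and lies in $\cN^{\ge p}\Pri\{p-1\}/p$. The divided Frobenius sends its image $\theta\in\cN^p\Pri/p$ to a generator of $\overline\Pri\{p\}/p$.

\medskip\noindent{\bf (S5)} \cite[Definition 1.7 and \S4]{BM}. A regular ring $A$ is $F$-smooth. This means that the Nygaard filtration on each $\Pri_A\{i\}$ is complete, and that the fibre of $\varphi_k:\cN^k\Pri_A\to\overline\Pri_A\{k\}$ has $p$-complete Tor-amplitude over $A$ in degrees $\ge k+2$.

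\medskip
For a field $F$ of characteristic zero we identify $H^2(F,\mu_{p^\nu}^{\otimes2})$ with $K_2(F)/p^\nu$ by \cite{MS}.

\begin{prop}\label{purity}
Let $A$ be a regular local ring with closed point $x$, whose fraction field $F$ has characteristic zero.

{\rm (a)} If $\dim A\ge2$, then $H^q_x(A,\Z/p^\nu(2))=0$ for $q\le3$.

{\rm (b)} If $\dim A=1$, there is an isomorphism $H^3_x(A,\Z/p^\nu(2))\cong k(x)^\times/p^\nu$ under which the boundary map from $K_2(F)/p^\nu$ is the tame symbol.
\end{prop}

\begin{proof}[Reducing Theorem \ref{inj} to Proposition \ref{purity}]
We begin with two facts about the complex
\begin{equation}\label{gersten}
K_2(K)\xrightarrow{\partial}\bigoplus_{y\in U^{(1)}}k(y)^\times\xrightarrow{\dv}\bigoplus_{x\in U^{(2)}}\Z,
\end{equation}
whose terms we write additively: \emph{the map $\dv$ is onto, and the homology in the middle is a torsion group.}

To see this, take the coniveau spectral sequence $E_r^{c,q}$ for the $K$-theory of $U$ \cite{Q}. The two groups in question are $E_2^{2,-2}$ and $E_2^{1,-2}$. Both $K_0(R)=\Z$ and $K_1(R)=R^\times$ inject into the $K$-groups of $K$. Hence $E_\infty^{2,-2}=E_\infty^{1,-2}=0$. The only differential that can affect $E_2^{2,-2}$ starts at $E_2^{0,-1}=R^\times$. It is zero, because units lift to $K_1(R)$. So $E_2^{2,-2}=0$. For $r\ge2$ no differential enters $E_r^{1,-2}$, and the outgoing one lands in a quotient of $\CH^{r+1}(U)$. That group is torsion: by \cite[Theorem 8.2]{GS}, the rational Chow groups of a regular scheme are the graded pieces of its rational $K_0$. So $E_2^{1,-2}$ is torsion.

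Let $H^3_{(c)}$ be the colimit of the groups $H^3_Z(U,\Z/p^\nu(2))$ over closed subsets $Z$ of codimension $\ge c$. By (S1) there are exact sequences
$$H^3_{(c+1)}\to H^3_{(c)}\to\bigoplus_{x\in U^{(c)}}H^3_x(\cO_{U,x},\Z/p^\nu(2)).$$
Part (a) of the proposition gives $H^3_{(2)}=0$. Part (b) then identifies $H^3_{(1)}$ with a subgroup of $\bigoplus_yk(y)^\times/p^\nu$. We obtain an exact sequence
\begin{equation}\label{h3}
K_2(K)/p^\nu\xrightarrow{\partial}H^3_{(1)}\to H^3(R,\Z/p^\nu(2))\to H^3(K,\mu_{p^\nu}^{\otimes2}).
\end{equation}
Since the tame symbol of a discrete valuation is onto, the isomorphism in (b) is unique. It is therefore compatible with unramified extensions of discrete valuation rings, and it turns $\iota_s$ into multiplication by $p^s$.

Lift $\gamma$ to $\bar z\in H^3_{(1)}$, and represent $\bar z$ by $z\in\bigoplus_yk(y)^\times$. We claim that $p^\nu$ divides $\dv z$. Let $x\in U^{(2)}$, and let $A$ be the strict henselization of $\cO_{U,x}$. By (S3), $H^3(A,\Z/p^\nu(2))=0$. So \eqref{h3} for $A$ shows that the pull-back of $z$ lies in the image of $\partial$ modulo $p^\nu$. Its divisor is thus divisible by $p^\nu$. Strict henselization preserves lengths, so this divisor is the coefficient of $\dv z$ at $x$. The claim follows.

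Since $\dv$ is onto, we may change $z$ by a multiple of $p^\nu$ so that $\dv z=0$. The homology of \eqref{gersten} is torsion, so $kp^sz=\partial\xi$ for some $\xi\in K_2(K)$, some $s$, and some $k$ prime to $p$. Thus $k\,\iota_s(\bar z)=\partial\xi$ modulo $p^{\nu+s}$. By \eqref{h3} with exponent $\nu+s$ we get $k\,\iota_s(\gamma)=0$, and hence $\iota_s(\gamma)=0$.
\end{proof}

For a scheme $X$ let $C^i(X)$ be the cofibre of $\Z/p^\nu(i)(X)\to R\Gamma_\et(X[1/p],\mu_{p^\nu}^{\otimes i})$.

\begin{lem}\label{support}
Let $A$ be a regular ring flat over $\Z$, let $t\in A$ be a non-zero-divisor modulo $p$, and let $i\ge1$. Then the fibre of $C^i(A)\to C^i(A[1/t])$ lies in degrees $\ge i+1$.
\end{lem}

\begin{proof}
For a functor $G$ from rings to complexes write $G_t$ for the fibre of $G(A)\to G(A[1/t])$. By d\'evissage we may take $\nu=1$. Put $i'=i+p-1$, and let $V^i$ be the cofibre of $v_1:\Z/p(i)\to\Z/p(i')$. By (S4), $C^i$ is a filtered colimit of successive extensions of $V^i,V^{i+p-1},\dots$. So it suffices to show that $V^i_t$ lies in degrees $\ge i+1$ for every $i\ge1$.

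For the rest of the proof all prismatic objects are taken modulo $p$. We write $\cN^{\ge k}\{i\}$ for $\cN^{\ge k}\Pri\{i\}$ and $\cN^k$ for $\cN^k\Pri$. These objects are obtained by quasisyntomic descent from $p$-torsion free quasiregular semiperfectoid rings. On those rings they are ordinary modules and $v_1$ is injective. So the quotients and factorizations below can be checked on elements.

\emph{Step 1.} Let $E^k$ be the fibre of $\varphi_k:\cN^k\to\overline\Pri\{k\}$. Both terms commute with localization, so $E^k(A[1/t])=E^k(A)[1/t]$. Put $\bar A=A/p$. Since $\bar A\to\bar A[1/t]$ is injective,
$$E^k_t=\bigl(E^k(A)\otimes^L_{\bar A}(\bar A[1/t]/\bar A)\bigr)[-1].$$
By (S5), $E^k_t$ lies in degrees $\ge k+3$.

\emph{Step 2.} By (S4), multiplication by $v_1$ raises the Nygaard filtration by $p$. For $k\ge i'$ put
$$\Phi^k=\cN^{\ge k}\{i'\}\big/v_1\cN^{\ge k-p}\{i\}.$$
This is the twisted Nygaard filtration of \cite[\S3]{BM}. By (S5) it is complete on $A$ and on $A[1/t]$. Its $k$-th graded piece is the cofibre of $\theta:\cN^{k-p}\to\cN^k$. The class $\theta$ induces an isomorphism $\overline\Pri\{k-p\}\cong\overline\Pri\{k\}$, compatible with the divided Frobenius maps. So the graded piece is also the cofibre of $E^{k-p}\to E^k$. By Step 1 and completeness, $\Phi^k_t$ lies in degrees $\ge k-p+2$. In particular,
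\begin{equation}\label{bounds}
\Phi^{i'}_t\ \text{ lies in degrees}\ge i+1,\qquad\Phi^{i'+1}_t\ \text{ lies in degrees}\ge i+2.
\end{equation}

\emph{Step 3.} The class $v_1$ acts invertibly on the left term of the sequence in (S1). By (S4), $\Pri\{i'\}/v_1\Pri\{i\}=\overline\Pri\{i'\}$. Hence $V^i$ is the fibre of
$$\can-\varphi:\ M\to\overline\Pri\{i'\},\qquad\text{where } M=\cN^{\ge i'}\{i'\}\big/v_1\cN^{\ge i}\{i\}.$$
The map $\can$ factors through $\Phi^{i'}$. By \eqref{bounds} it is zero on $H^q(M_t)$ for $q\le i$.

Since $i+p=i'+1$, there is a projection $M\to\cN^{i'}$ with fibre $\Phi^{i'+1}$. The map $\varphi$ is this projection followed by $\varphi_{i'}:\cN^{i'}\to\overline\Pri\{i'\}$. So the fibre of $\varphi$ on $M_t$ is an extension of $E^{i'}_t$ by $\Phi^{i'+1}_t$, and it lies in degrees $\ge i+2$. Thus $\varphi:H^q(M_t)\to H^q(\overline\Pri\{i'\}_t)$ is bijective for $q\le i$. The same holds for $\can-\varphi$. Therefore $H^q(V^i_t)=0$ for $q\le i$.
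\end{proof}

\begin{proof}[Proof of Proposition \ref{purity}]
If $p\in A^\times$, both parts follow from absolute purity \cite{Fu} and the compatibility of residues with the tame symbol. So assume that $k(x)$ has characteristic $p$. Put $X'=\Spec A\setminus\{x\}$. Since $X'[1/p]=\Spec A[1/p]$, we have
$$H^q_x(A,\Z/p^\nu(2))=H^{q-1}\bigl(\mathrm{fib}(C^2(A)\to C^2(X'))\bigr).$$
By (S3), both $C^2(A)$ and $C^2(X')$ lie in degrees $\ge2$. So this group is zero for $q\le2$. For $q=3$ it is the kernel of $H^2(C^2(A))\to H^2(C^2(X'))$.

(a) The ring $A/p$ is Cohen--Macaulay of positive dimension. So the maximal ideal of $A$ contains an element $t$ which is a non-zero-divisor modulo $p$. By Lemma \ref{support}, $H^2(C^2(A))$ injects into $H^2(C^2(A[1/t]))$. This map factors through $H^2(C^2(X'))$, so the kernel above is zero.

(b) Now $C^2(X')=0$, and the group is $H^2(C^2(A))$. It is the group of sections of the lowest \'etale cohomology sheaf of $C^2$, which is supported at $x$. Let $F^{sh}$ be the fraction field of the strict henselization of $A$, and $k^s$ its residue field. By (S3), the stalk of the sheaf is the quotient of $K_2(F^{sh})/p^\nu$ by the symbols of units. These symbols generate the kernel of the tame symbol \cite[\S7.1]{GSz}. So the tame symbol identifies the stalk with $(k^s)^\times/p^\nu$, compatibly with the Galois action. The group $(k^s)^\times$ has no $p$-torsion. By Hilbert's Theorem 90 the invariants of the stalk are $k(x)^\times/p^\nu$.
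\end{proof}

\section{Proof of Theorem \ref{thm2}}
We need two more known results.

\medskip\noindent{\bf (U)} If a domain $\cO$ is a semi-localization of a smooth $\Z$-algebra, then $N(\cO,D')=0$ for every Azumaya $\cO$-algebra $D'$. When $\cO$ is a $\Z_{(p)}$-algebra this is \cite[Theorem 3.2]{P1}. In general apply \cite[Theorem 1.1]{CF} to the totally isotropic group $SL_{1,M_2(D')}$.

\medskip\noindent{\bf (MS)} Let $E$ be a central simple algebra of prime index $p$ over a field $L$ of characteristic zero, and let $b\in L^\times$. If $(b)\cup[E]=0$ in $H^3(L,\mu_p^{\otimes2})$, then $b\in\Nrd(E^\times)$ \cite[Theorem 12.2]{MS}. Moreover, the maps $\iota_s:H^3(L,\mu_p^{\otimes2})\to H^3(L,\mu_{p^{1+s}}^{\otimes2})$ are injective, because the Galois symbol in degree two is onto.

\begin{prop}\label{wild}
Let $R$ have characteristic zero, and let $m=p^rm'$ with $r\ge1$ and $p\nmid m'$. Then $p^{r-1}$ kills $N(R,D)_{(p)}$.
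\end{prop}

\begin{proof}
Let $a\in R^\times$ be a reduced norm from $D_K$. By Section \ref{agreements} there are a smooth $\Z$-algebra $B$, an Azumaya $B$-algebra $\tilde D$ of degree $m$, a unit $\tilde a\in B^\times$, and a map $B\to R$ taking $(\tilde D,\tilde a)$ to $(D,a)$. The Brauer class $m'[\tilde D]$ is killed by $p^r$. By (S1) it lifts to some $\beta\in H^2(B,\Z/p^r(1))$. Put
$$\gamma=(\tilde a)\cup\beta\in H^3(B,\Z/p^r(2)).$$
The element $a$ is a product of norms from finite extensions of $K$ which split $D_K$. So $\gamma$ vanishes over $K$, by the projection formula. By Theorem \ref{inj}, $\iota_s(\gamma)$ vanishes over $R$ for some $s$.

Extend $B\to R$ to a surjection from a polynomial $B$-algebra, possibly in infinitely many variables. Let $T$ be the henselization of that algebra along the kernel. By (S2), $\iota_s(\gamma)$ vanishes over $T$. The ring $T$ is a filtered colimit of smooth $B$-algebras. Hence there is a factorization $B\to B'\to R$ with $B'$ smooth over $\Z$, such that $\iota_s(\gamma)$ vanishes over $B'$. Let $\cO$ be the semi-localization of $B'$ at the preimages of the maximal ideals of $R$. As in Lemma \ref{limit}, it is a domain. Let $F$ be its fraction field.

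Let $F_1$ be the fixed field of a pro-$p$ Sylow subgroup of the absolute Galois group of $F$. The index of $\tilde D_{F_1}$ is $p^\rho$ with $\rho\le r$. We claim that $\tilde a^{\,p^{r-1}}$ is a reduced norm over $F_1$. This is clear if $\rho=0$. Otherwise take a splitting field $L'/F_1$ of degree $p^\rho$. Since the absolute Galois group of $F_1$ is pro-$p$, there is an intermediate field $L$ with $[L':L]=p$. Then $[L:F_1]=p^{\rho-1}$, and $\tilde D_L$ has index $p$. The restriction of $\iota_s(\gamma)$ to $L$ is zero, and it is the image of
$$m'\,(\tilde a)\cup[\tilde D_L]\in H^3(L,\mu_p^{\otimes2})$$
under $\iota_{r+s-1}$. By (MS), $\tilde a$ is a reduced norm over $L$. Field norms take reduced norms to reduced norms. So $\tilde a^{\,p^{\rho-1}}$ is a reduced norm over $F_1$, and the claim follows.

The claim holds already over a finite subextension of $F_1/F$, whose degree $k$ is prime to $p$. Taking the norm to $F$, we see that $\tilde a^{\,kp^{r-1}}$ is a reduced norm over $F$. By (U) it is a reduced norm over $\cO$. Applying $\cO\to R$ gives $a^{kp^{r-1}}\in\Nrd(D^\times)$.
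\end{proof}

\begin{proof}[Proof of Theorems \ref{thm2} and \ref{thm1}]
If $R$ has positive characteristic, it contains a field, and $N(R,D)=0$ by \cite{P2}. So let $R$ have characteristic zero. By Section \ref{agreements} we may assume that $m=n$. Then $N(R,D)$ is the sum of its $p$-primary parts for $p\mid n$. If $p\in R^\times$, the $p$-primary part is zero by Corollary \ref{tame}. If $p\notin R^\times$, it is killed by $p^{v_p(n)-1}$ by Proposition \ref{wild}. Hence $e$ kills $N(R,D)$. This proves Theorem \ref{thm2}, and Theorem \ref{thm1} is the case $e=1$.
\end{proof}

\end{document}
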